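\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\GG}{\mathcal G}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\restate}[3]{\medskip\par\noindent{\bf #1 \ref{#2}.} {\it #3}\par\medskip}

\begin{document}

\title[Geometric finiteness of the figure-eight knot group]{Geometric finiteness of the figure-eight knot group in the mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Kent--Leininger representation of the figure-eight knot group in the mapping class group of the thrice-punctured torus is geometrically finite: it induces a quasi-isometric embedding of the coned-off Cayley graph in the curve complex. We also show that the only non-annular proper subsurfaces in which its orbits have large projections are the one-holed tori preserved by the cusp subgroups.
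\end{abstract}

\maketitle

\section{Introduction}

Farb and Mosher \cite{FM} carried convex cocompactness over from Kleinian groups to mapping class groups. By work of Kent--Leininger \cite{KL08} and Hamenst\"adt \cite{Ham}, a finitely generated subgroup is convex cocompact exactly when its orbit map to the curve complex is a quasi-isometric embedding. Mosher \cite{Mosher} asked for a theory, and for examples, of geometrically finite subgroups, in which cusps are allowed. Following \cite{DDLS,ABDHMW}, we call a subgroup (reducibly) \emph{geometrically finite} if it is hyperbolic relative to finitely many reducible subgroups and its coned-off Cayley graph embeds equivariantly and quasi-isometrically in the curve complex. The standard examples are Veech groups and groups built by combination theorems. To our knowledge, no lattice in $\mathrm{PSL}_2(\mathbb C)$ has been shown to occur.

Let $\Gamma$ be the fundamental group of the figure-eight knot complement, and let $\Sigma$ be the thrice-punctured torus. Kent and Leininger \cite{KL} discovered a representation
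$$\Delta:\Gamma\to\Mod(\Sigma)$$
which is \emph{type-preserving}: it takes loxodromic elements to pseudo-Anosov classes and parabolic elements to reducible ones. They state the expectation that the resulting purely pseudo-Anosov surface subgroups are convex cocompact. Being type-preserving is a condition on one element at a time, however, and gives no uniform control on orbits. In this article we obtain such control for the whole lattice.

\subsubsection*{The orbit in the curve complex}
Each cusp $p$ of $\Gamma$ determines a curve $c_p$ on $\Sigma$. It bounds a disc containing the three punctures on one side and a one-holed torus $W_p$ on the other. In \S\ref{edges} we define a graph $\GG$, whose vertices are the cusps, which is quasi-isometric to the Cayley graph of $\Gamma$ with the cusp subgroups coned off.

\begin{theorem}\label{main}
The map $p\mapsto c_p$ is a $\Gamma$-equivariant quasi-isometric embedding of $\GG$ in the curve complex $\CC(\Sigma)$. Thus $\Delta(\Gamma)$ is geometrically finite.
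\end{theorem}

This confirms the expectation of Kent and Leininger, for surface subgroups and for all others.

\begin{corollary}\label{cc}
If $G<\Gamma$ is finitely generated and contains no parabolics, then $\Delta(G)$ is convex cocompact. Moreover, let $S$ be a closed surface which is a finite cover of the torus, branched over the three punctures and ramified at each of their preimages. Then any lift to $\Mod(S)$ of a finite index subgroup of $\Delta(G)$ is convex cocompact, and the associated extension of $\pi_1(S)$ is Gromov hyperbolic.
\end{corollary}

The corollary applies in particular to the surface subgroups of $\Gamma$ counted by Han, Rao and Wan \cite{HRW} and to those built by Lafont, Rao and Sun \cite{LRS}. Hierarchically hyperbolic surface-by-surface groups are studied in \cite{DDLRS}.

Two earlier results are close to Theorem \ref{main}. Dowdall, Kent and Leininger \cite{DKL} studied the embedding of a fibered $3$-manifold group given by the Birman sequence. That embedding is not type-preserving, but they showed that its finitely generated purely pseudo-Anosov subgroups are convex cocompact. Bestvina, Bromberg, Kent and Leininger \cite{BBKL} showed that undistorted purely pseudo-Anosov subgroups are convex cocompact. Their criterion does not apply to a group with cusps, and we do not use it.

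\subsubsection*{Bounded curves and subsurface projections}
Our approach comes from the work of Brock, Bromberg, Canary and Minsky \cite{BBCM}. They show that a curve of bounded length in a Kleinian surface group projects close to the geodesics joining the end invariants, and that its position is governed by the topological order of curves in the $3$-manifold. We apply this principle to a family of curves given in advance. For two cusps of $\Gamma$ we construct a path of markings between them, and prove that all of these markings have bounded length in a single quasifuchsian manifold (Theorem \ref{bounded}). Theorem \ref{main} then follows from the way the corresponding surfaces separate the two ends. The ordering theorem of \cite{BBCM} gives the following additional information. Here $\mu_E=\{c_p,c_{p'}\}$ is the filling pair of curves associated to an edge $E=[p,p']$ of $\GG$.

\begin{theorem}\label{proj}
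There is a constant $C$ with the following property. Let $W\subsetneq\Sigma$ be an essential subsurface which is not an annulus, a pair of pants, or one of the tori $W_p$. Then $d_W(\mu_E,\mu_{E'})\le C$ for all edges $E,E'$ of $\GG$.
\end{theorem}

The exclusion of $W_p$ is necessary, since the stabilizer of $p$ contains an element which is pseudo-Anosov on $W_p$. We make no claim about annuli.

\subsubsection*{Outline of the paper}
In Section \ref{back} we describe $\Delta$ by three points moving on a flat torus, and recall the results on Kleinian groups that we need. The edges of $\GG$ are those of the veering triangulation, and the paths we use are close to the rectangle hulls of Minsky and Taylor \cite{MT}.

In Section \ref{convex} we show that the horizontal and vertical variations of a curve are convex along these paths. This is an analogue of the nonpositive curvature of branched covers along disjoint lines, as used by Brady \cite{Brady}. The point that needs work is that convexity survives when the three moving points collide. In Section \ref{flaring} we deduce a flaring inequality, in the spirit of Bestvina and Feighn \cite{BF}, for measured laminations.

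In Section \ref{boundedsec} we prove the length bound by a maximum principle, modelled on Thurston's proof of the double limit theorem \cite{Th}. In Section \ref{ordering} we prove the results stated above.

\section{Background}\label{back}

We write $A\lesssim B$ if $A\le CB$ for a universal constant $C$, and $A\asymp B$ if this holds in both directions. A \emph{curve} is an essential non-peripheral simple closed curve in $\Sigma$, and $\ML$ is the space of compactly supported measured laminations on $\Sigma$.

\subsection{The representation}\label{rep}
Let $\varphi$ be the golden ratio. Embed $\Z[\varphi]$ as a lattice $\Lambda\subset\R^2$ using its two real embeddings. We call the coordinates $(\xi,\eta)$ horizontal and vertical, and set $T=\R^2/\Lambda$. Multiplication by $\varphi^2$ is the map $L=\diag(\varphi^2,\varphi^{-2})$, whose matrix in the basis $\varphi,1$ is $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Both $L$ and
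$$L-1=\diag(\varphi,-\varphi^{-1})$$
are automorphisms of $T$. So for $x\ne0$ the three points $0$, $x$ and $y=Lx$ are distinct. We call them the \emph{pegs}.

Let $B$ be the universal cover of $T\setminus\{0\}$. Its metric completion $\bar B$ is CAT(0), and is obtained by adding \emph{cone points} of infinite angle. The group of lifts to $B$ of powers of $L$ is $\Gamma$, and the cone points correspond to its cusps. The stabilizer $\Gamma_p\cong\Z^2$ of a cone point $p$ is generated by the rotation $r$ through $2\pi$ and the lift $l$ of $L$ that preserves every horizontal and vertical ray from $p$.

If $b\in B$ lies over $x$, let $\Sigma_b=T\setminus\{0,x,y\}$. These surfaces form a bundle over the contractible space $B$, so they are all identified with $\Sigma$ up to isotopy. If $\gamma\in\Gamma$ covers $L^k$, then the homeomorphism $L^k:\Sigma_b\to\Sigma_{\gamma b}$ defines $\Delta(\gamma)$. Up to the choice of base point, this is the representation of \cite{KL}.

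\begin{theorem}[Kent--Leininger \cite{KL}]\label{KL}
If $\gamma\in\Gamma$ is loxodromic, then $\Delta(\gamma)$ is pseudo-Anosov.
\end{theorem}

When $b$ is close to a cone point $p$, the pegs lie in a small round disc $D$ centered at $0$. Set $c_p=\partial D$ and $W_p=T\setminus D$. Let $\tau_p$ be the straight arc in $D$ from $x$ to $y$, and let $c_p'$ be the curve surrounding it. A minimal lamination disjoint from $c_p$ is \emph{inner} if it is $c_p$ or lies in $D$, and \emph{outer} otherwise.

\begin{lemma}\label{cusp}
Let $g_n=r^{a_n}l^{k_n}$ be distinct elements of $\Gamma_p$, and let $c$ be a curve with $i(c,c_p)>0$. After passing to a subsequence, the lengths of the curves $\Delta(g_n)c$ tend to infinity, and they converge projectively to a lamination $\nu$ which contains either $c_p$ or a lamination filling $W_p$. If $a_n$ is bounded, then $\nu$ is the horizontal or vertical foliation of $W_p$, and $\Delta(g_n)^{-1}\nu\to0$.
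\end{lemma}

\begin{proof}
No map on the linear path from $L$ to $\diag(1+\delta,1-\delta)$ has eigenvalue $0$ or $1$. We may therefore compute $\Delta(r)$ using the latter map, with $\delta>0$ small. Then $x$ and $y$ form a tight pair which travels once around $0$, while $y-x$ turns once in the opposite direction. Hence $\Delta(r)$ is the multitwist $T_{c_p}T_{c'_p}^{-2}$ or its inverse. The class $\Delta(l)$ is the identity on $D$ and acts as $L$ on $W_p$.

The curve $\Delta(l)^{k_n}c$ has length comparable to $\varphi^{2|k_n|}$. If $|k_n|\to\infty$, it converges projectively, along a subsequence, to the foliation of $W_p$ that $\Delta(l)^{k_n}$ expands. The multitwist adds length $O(|a_n|)$ and does not change the arcs in $W_p$. If $\varphi^{2|k_n|}=o(|a_n|)$, the twisting dominates and $\nu$ contains $c_p$. Otherwise $\nu$ contains the expanded foliation, and equals it when $a_n$ is bounded.
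\end{proof}

\subsection{Edges and admissible paths}\label{edges}
The lattice $\Lambda$ has no nonzero horizontal or vertical vector, so a vertical ray from a cone point $p$ meets no other cone point. We call these rays the \emph{vertical prongs} at $p$. They cut $\bar B$ into \emph{$\xi$-sectors}, indexed in order by $\Z$. Horizontal prongs and $\eta$-sectors are defined in the same way. The two families of prongs cut a neighborhood of $p$ into \emph{quadrants}, also indexed by $\Z$. The element $r$ shifts the sectors by $2$, and $l$ preserves each of them.

An \emph{edge} is a saddle connection $E$ of $\bar B$ whose vector is a unit of $\Z[\varphi]$. The absolute values $\xi_E,\eta_E$ of its coordinates satisfy $\xi_E\eta_E=1$. The cone points and edges form the graph $\GG$. The group $\Gamma$ acts transitively on the vertices, and freely with four orbits on the directed edges. The next lemma shows that $\GG$ is connected, so it is quasi-isometric to the coned-off Cayley graph.

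An edge path is \emph{admissible} if, at each interior vertex, its two edges lie in quadrants whose indices differ by at least $2$. Equivalently, they lie in different $\xi$-sectors and in different $\eta$-sectors.

\begin{lemma}\label{paths}
Any two distinct cone points are joined by an admissible path. An admissible path meets the union of the vertical prongs at a cone point in at most one point, and likewise for horizontal prongs.
\end{lemma}

\begin{proof}
An admissible path maps locally injectively, hence injectively, to the $\R$-tree dual to either foliation. This gives the second claim.

For the first, start with the CAT(0) geodesic. It is a chain of saddle connections meeting at angles at least $\pi$, so it satisfies the condition on quadrants. Suppose that one of them has a vector $u$ which is not a unit. After multiplication by a unit, $u$ is a nonnegative integer combination of the basis $1,\varphi^2$, with coefficient sum at least $2$. Hence the open rectangle with diagonal $u$ contains a point of $\Lambda$. Choose such a point $z$ closest to the diagonal. The triangle with vertices $0,z,u$ contains no other lattice point, so it lifts to $\bar B$, and we replace the saddle connection by the other two sides. These lie in the same quadrants as before at $0$ and at $u$, and in quadrants differing by $2$ at $z$. The process terminates because the rectangles shrink and $\Lambda$ is discrete.
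\end{proof}

Let $E=[p,p']$ be an edge with vector $u$. At the point of $E$ where $x=su$, with $0<s<1$, we have $y-x=sw$, where $w=(L-1)u$. The slopes of $u$ and $w$ have opposite signs, and $u,w$ is a basis of $\Lambda$. The arcs $\tau_p$ and $\tau_{p'}$ together form a closed geodesic of $T$ in direction $w$, which passes through $x$ and $y$ and misses $0$.

The midpoint of $E$ lies on no prong. There the pegs span the two triangles $\pm(0,u/2,Lu/2)$, which meet only at their vertices and whose complement is an open hexagon. The curves $c_p$ and $c_{p'}$ bound neighborhoods of these triangles, so the pair $\mu_E=\{c_p,c_{p'}\}$ fills $\Sigma$.

Let $\Sigma_E$ be the surface over the midpoint, with the flat metric given by the coordinates $(\xi/\xi_E,\eta/\eta_E)$. Let $X_E$ be the conformally equivalent hyperbolic surface, and $\ell_E$ its length function. These choices are equivariant and there are finitely many orbits of edges, so
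\begin{equation}\label{fill}
\ell_E(\lambda)\asymp i(\lambda,\mu_E)\qquad(\lambda\in\ML).
\end{equation}

\subsection{Variations and hooks}\label{hooks}
The completion $\widehat\Sigma_b$ of the universal cover of the flat surface $\Sigma_b$ is CAT(0). Its cone points correspond to the maximal peripheral subgroups of $\pi_1(\Sigma)$, so they are identified for all $b$. A curve $\alpha$ has an axis in $\widehat\Sigma_b$, which is a straight line or a polygonal line with vertices at cone points. The angle of the axis at a cone point is at most $2\pi$, since otherwise the axis would cross its translate by a peripheral element.

Let $h_\alpha(b)$ and $v_\alpha(b)$ be the total variations of $\xi$ and $\eta$ over one period of the axis. They are the intersection numbers of $\alpha$ with the vertical and horizontal foliations of $\Sigma_b$, and so extend continuously to $\ML$.

Two pegs lie on one vertical leaf only if $b$ lies on a vertical prong. For all other $b$, no side of the axis is vertical, and we define a \emph{$\xi$-hook} to be a vertex of the axis at which $\xi$ has a local extremum. We define \emph{$\eta$-hooks} in the same way. Hooks are counted per period, and are only considered for $b$ on no prong.

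Call an $\alpha$-invariant path in $\widehat\Sigma_b$ \emph{efficient} if $\xi$ is strictly monotone along it, except at cone points which it enters and leaves through different $\xi$-sectors. An efficient path projects without backtracking to the tree dual to the vertical foliation, so it may be used to compute $h_\alpha$ and the $\xi$-hooks. We will use two facts.
\begin{itemize}
\item Near a point on no vertical prong, $h_\alpha$ is an affine function of $\xi(x)$ and the $\xi$-hooks are constant. Indeed, an efficient path survives small motions of the pegs.
\item Both are unchanged when $b$ moves vertically, since the pegs are then carried by an isotopy preserving every vertical leaf.
\end{itemize}

\subsection{Kleinian surface groups}\label{kleinian}
Let $AH(\Sigma)$ be the space of discrete faithful representations $\rho:\pi_1(\Sigma)\to\mathrm{PSL}_2(\mathbb C)$ which are parabolic at the punctures. We write $N_\rho$ for the quotient manifold, $\ell_\rho$ for its length function, $\alpha^*$ for the geodesic representative of $\alpha$, and $\nu^\pm$ for the end invariants.

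Choose equivariantly an ideal triangulation of each $\Sigma_E$, and let $Y_E(\rho)\to N_\rho$ be the pleated surface realizing it. We use two estimates from \cite{Th}, namely Theorem 3.3 (efficiency of pleated surfaces) and Theorem 2.2.

\begin{theorem}[Thurston]\label{thurston}
\leavevmode
\begin{enumerate}
\item For all $\rho$, $E$ and curves $\alpha$, we have $0\le\ell_{Y_E(\rho)}(\alpha)-\ell_\rho(\alpha)\lesssim\ell_E(\alpha)$.
\item Fix $E$, and let $Y_n$ be a divergent sequence in the Teichm\"uller space of $\Sigma$. After passing to a subsequence, there are $\lambda_n\in\ML$ and a constant $C$ such that $|\ell_{Y_n}(\alpha)-i(\lambda_n,\alpha)|\le C\ell_E(\alpha)$ for all $n$ and all curves $\alpha$.
\end{enumerate}
\end{theorem}

We also use the non-annular case of the ordering theorem \cite[Theorem 1.3]{BBCM}.

\begin{theorem}[Brock--Bromberg--Canary--Minsky]\label{BBCM}
For every $M$ there is a constant $c$ with the following property. Let $\rho\in AH(\Sigma)$, let $W$ be an essential subsurface other than an annulus or a pair of pants, and let $\alpha$ be a curve which crosses $\partial W$ and has $\ell_\rho(\alpha)\le M$. If $d_W(\alpha,\nu^-)>c$, then $\alpha^*$ lies above the geodesic representatives of the components of $\partial W$ that it crosses, and $d_W(\alpha,\nu^+)\le c$.
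\end{theorem}

\section{Convexity and hooks}\label{convex}

In this section we follow a curve as $b$ moves along an admissible path. Proposition \ref{convexity} says that its variations are convex, and that hooks are created or destroyed only when a derivative jumps. Proposition \ref{length} says that a long curve has many hooks.

\begin{proposition}\label{convexity}
Let $\alpha$ be a curve. Along an admissible path parametrized by the variation of $\xi$, the function $h_\alpha$ is convex and piecewise affine. The $\xi$-hooks change only at points where its derivative jumps. If the jump is $J$, the number of $\xi$-hooks that appear or disappear is $\lesssim J$, and the others keep their order along the axis. The same holds for $v_\alpha$ and the $\eta$-hooks.
\end{proposition}

\begin{proof}
We treat $\xi$. The proof for $\eta$ is the same after exchanging $x$ and $y$ and rescaling.

By \S\ref{hooks}, it suffices to study $b$ near a cone point $p$, as it passes from a $\xi$-sector $j$ to a $\xi$-sector $k\ne j$. This is the situation at a vertex of the path. Where the path crosses a vertical prong, we reduce to it, with $|j-k|=1$, by sliding vertically along the prong.

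Let $s=|\xi(x)|$. The pegs have $\xi$-coordinates $st$, where the \emph{position} $t$ takes the values $0,1,\varphi^2$ in \emph{positive} sectors and $0,-1,-\varphi^2$ in \emph{negative} ones. Positive and negative sectors alternate, and distinct positions in one sector differ by at least $1$.

If $\alpha$ is outer, it is a straight line missing $D$, so $h_\alpha$ is constant and there are no hooks. If $\alpha$ is inner, then $h_\alpha=sf_j(\alpha)$ in sector $j$, where $f_j(\alpha)$ is at least the number of hooks. The proposition holds in both cases.

Otherwise, put $\alpha$ in minimal position with $\partial D$. Its arcs in $W_p$ are simple, so we may straighten them to \emph{segments} parallel to primitive vectors of $\Lambda$. Its arcs in $D$, which we call \emph{strands}, are simple and separate the pegs. A strand is a \emph{right strand} if both of its ends are on the right half of $\partial D$, a \emph{left strand} if both are on the left half, and a \emph{through strand} otherwise. Every segment has one end on each half, so there are equally many right and left strands.

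Cut $D$ along the vertical rays going down from the pegs. A strand then reads a reduced word in three letters, one for each peg. Represent it by a path which visits the corresponding pegs in order and is $\xi$-monotone in between. Together with the segments, these paths form an efficient representative of $\alpha$. Hence in sector $j$
$$h_\alpha=h_\alpha(p)+s\sum_\sigma f_j(\sigma),$$
where $\sigma$ runs over the strands, and the constant $h_\alpha(p)$ does not depend on $j$. The jump of the derivative is $J=\sum_\sigma(f_j(\sigma)+f_k(\sigma))$.

Let $e_j(\sigma)$ be the number of hooks of $\sigma$, less one if $\sigma$ is a right or left strand. This number is even. Let $\min_j$ and $\max_j$ be the extreme positions that $\sigma$ visits. Each pair of hooks counted by $e_j$ accounts for a backward run of length at least $s$, which contributes twice to the variation. Thus
\begin{equation}\label{strand}
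f_j\ \ge\
\begin{cases}
e_j&\text{for a through strand,}\\
e_j-2\min_j&\text{for a right strand,}\\
e_j+2\max_j&\text{for a left strand,}
\end{cases}
\end{equation}
with equality when $e_j=0$. A right or left strand closes up along its half of $\partial D$ to a simple loop. This loop encloses a nonempty set $Q$ of pegs, the same in all sectors, and every peg of $Q$ occurs in its word.

\smallskip
{\bf Case 1:} $j-k$ is odd. Each peg has opposite positions in the two sectors. For a right strand this gives $\min_j+\min_k\le0$. Equality forces $Q$ to be a single peg, and otherwise the sum is at most $-1$. By (\ref{strand}), one of the following holds:
\begin{itemize}
\item $f_j+f_k\ge\max(2,e_j+e_k)$;
\item $f_j+f_k=0$, $e_j=e_k=0$, and $Q$ is a single peg $P$.
\end{itemize}
In the second case the loop is peripheral, and its word has the form $UP^{\pm1}U^{-1}$. Its only hook is then, in both sectors, the cone point of $\widehat\Sigma_b$ fixed by the loop.

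The same alternative holds for left strands. A through strand either satisfies the first condition, or has $f_j=f_k=0$ and no hooks. So $J\ge0$, the strands with $f_j+f_k>0$ carry at most $2J$ hooks in the two sectors together, and the other strands keep their hooks.

\smallskip
{\bf Case 2:} $j-k$ is even. By symmetry we may assume that both sectors are positive. Write $O$ for the letter of the peg $0$. If we forget one of $x,y$, the two remaining pegs make $(k-j)/2\neq0$ full turns around each other. The two-letter word of a right or left strand is therefore conjugated by a nonzero power of the boundary word.

For a left strand, $f_j\ge e_j$. Either $f_j\ge2$, or $f_j=0$ and the word is $O^{\pm1}$. The latter cannot hold in both sectors, since $O$ commutes with no nonzero power of the boundary word. Hence $f_j+f_k\ge\max(2,e_j+e_k)$.

For a right strand, we claim that $f_j+f_k\ge0$. This is clear if $\min_j=\min_k=0$. Suppose, say, that $\min_j>0$, so that $O$ does not occur in the word in sector $j$. Choose $P\in Q$, and let $t\ge\min_j$ be its position. Forgetting the peg other than $0$ and $P$ leaves the word $P^{\pm1}$. In the conjugate of this word by a nonzero power of the boundary word, $P$ occurs between two occurrences of $O^{\pm1}$. So in sector $k$ the strand visits the positions $0,t,0$ in this order. Thus $f_k\ge2t\ge-f_j$, as claimed.

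It follows that $J\ge0$, and that there are at most $J/2$ left strands, hence at most $J/2$ right strands. A right strand satisfies $e_j+e_k\le f_j+f_k+4\varphi^2$. The total number of hooks in the two sectors is therefore $\lesssim J$.
\end{proof}

For a curve $\alpha$ and an admissible path, let $m$ be the total number of hooks of both kinds. Let $\Phi$ be the sum of the derivative of $h_\alpha$ with respect to the variation of $\xi$ and the derivative of $v_\alpha$ with respect to the variation of $\eta$. Then $\Phi$ is nondecreasing, and if $b$ precedes $b'$ on the path,
\begin{equation}\label{mPhi}
|m(b')-m(b)|\lesssim\Phi(b')-\Phi(b).
\end{equation}
The average of $\Phi$ over a directed edge $E=[p,p']$ is
$$\Psi_E(\alpha)=\frac{h_\alpha(p')-h_\alpha(p)}{\xi_E}+\frac{v_\alpha(p')-v_\alpha(p)}{\eta_E}.$$
The number $h_\alpha(p)$ is the value of $h_\alpha$ on any vertical prong at $p$, and similarly for $v_\alpha(p)$. Hence these functions and $\Psi_E$ extend continuously to $\ML$. For every $\lambda\in\ML$, the functions $h_\lambda$ and $v_\lambda$ are convex along admissible paths, and $\Psi_E(\lambda)$ is nondecreasing. By equivariance and homogeneity, if $q$ is an endpoint of $E$, then
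\begin{equation}\label{upper}
h_\lambda(q)\lesssim\xi_E\,\ell_E(\lambda),\qquad v_\lambda(q)\lesssim\eta_E\,\ell_E(\lambda),\qquad|\Psi_E(\lambda)|\lesssim\ell_E(\lambda).
\end{equation}

\begin{proposition}\label{length}
Let $E=[p,p']$ be an edge of an admissible path, neither the first nor the last. Suppose that the curve $\alpha$ has at most $n$ hooks at points of the path just before and just after each of $p$ and $p'$. Then $\ell_E(\alpha)\lesssim n$.
\end{proposition}

\begin{proof}
Let $u$ and $w$ be as in \S\ref{edges}. We assume that $u$ has positive slope, the other case being symmetric. Take $b\in E$ and $b'$ on the preceding edge, both close to $p$. Call a strand of $\alpha$ at $p$ \emph{rough} if it has a hook at $b$ or at $b'$, and \emph{smooth} otherwise. There are at most $2n$ rough strands.

We claim that a smooth strand has positive slope and does not separate $x$ from $y$. At both $b$ and $b'$ it is represented by a path avoiding the pegs along which $\xi$ and $\eta$ are monotone, because its angles at cone points are at most $2\pi$. Suppose for instance that the strand has positive slope, with a peg $P$ on its upper left and a peg $P'$ on its lower right. Forget the third peg. Such a monotone path exists exactly when $P-P'$ is not in the lower right quadrant. It is then unique up to isotopy, and a full turn of $P-P'$ changes its class. So the arguments of $P-P'$ at $b$ and $b'$, lifted continuously to $\R$, lie in three consecutive quadrants, of which the middle one is the upper left. By admissibility their quadrant indices differ by at least $2$. Hence they lie in the outer two quadrants, and $P-P'$ has positive slope. The same reasoning applies to a strand of negative slope.

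Thus, for each pair of pegs that a smooth strand separates, the slope of their difference has the same sign as the slope of the strand. Every strand separates $0$ from $x$ or from $y$, and at $b$ the vectors $x$ and $y$ have positive slope. The vector $y-x$ has negative slope. The claim follows.

In particular, smooth strands miss $\tau_p$. A rough strand with $k$ hooks at $b$ consists of at most $k+1$ monotone pieces, each of which visits each peg at most once. It therefore meets $\tau_p$ at most $O(k+1)$ times. Treating an inner curve as a single rough strand, we find in all cases that $i(\alpha,\tau_p)\lesssim n$. In the same way, $i(\alpha,\tau_{p'})\lesssim n$.

It remains to count the smooth strands at $p$. Consider a maximal subpath of $\alpha$ made of segments joined by $k\geq1$ smooth strands. At $b$ it is monotone of positive slope. The preimage of $\tau_p\cup\tau_{p'}$ in $\R^2$ is a family of parallel lines of negative slope, one for each row of $\Lambda$ in direction $w$. Each segment advances by at least one row, always in the same sense. So the subpath crosses at least $k$ of the lines. These are transverse crossings of flat geodesics, and cannot be removed by homotopy. The number of smooth strands is therefore at most $i(\alpha,\tau_p)+i(\alpha,\tau_{p'})\lesssim n$.

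We conclude that $i(\alpha,c_p)\lesssim n$, and likewise $i(\alpha,c_{p'})\lesssim n$. Now apply (\ref{fill}).
\end{proof}

We next record what this says about laminations that miss a cusp curve.

\begin{lemma}\label{disjoint}
Let $\lambda$ be a minimal measured lamination disjoint from $c_p$.
\begin{enumerate}
\item The functions $h_\lambda$ and $v_\lambda$ are nondecreasing along every admissible path starting at $p$. If $\lambda$ is inner, they leave $p$ with positive derivative in each sector.
\item If $q\ne p$, then $i(\lambda,c_q)>0$. In particular $c_q\ne c_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lamination $\lambda$ is a limit of weighted inner curves or of weighted outer curves. For these curves the initial derivatives are nonnegative, so the first claim follows from convexity.

The identity $h_\alpha=sf_j(\alpha)$ for inner curves holds on a neighborhood of $p$ independent of $\alpha$, so it passes to an inner $\lambda$. If $b$ lies on no prong, the vertical foliation of $\Sigma_b$ is arational. Since $\lambda$ does not fill, $h_\lambda(b)>0$. Thus $f_j(\lambda)>0$, and the same argument applies to $v_\lambda$.

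For (2), suppose that $i(\lambda,c_q)=0$, and let $E_1,\dots,E_k$ be an admissible path from $p$ to $q$. By (\ref{fill}) we have $k\ge2$. Applying (1) at both ends shows that $h_\lambda$ and $v_\lambda$ are constant along the path, and that $\lambda$ is outer at $p$. Extend the path backwards by one edge. An outer curve $\alpha$ has $m=\Phi=0$ near $p$ in every sector. So Proposition \ref{length} and (\ref{mPhi}) give $\ell_{E_1}(\alpha)\lesssim\Psi_{E_2}(\alpha)$. In the limit, $\ell_{E_1}(\lambda)\lesssim\Psi_{E_2}(\lambda)=0$, which is absurd.
\end{proof}

\section{Flaring along chains}\label{flaring}

An admissible path can stay near a cusp $p$ for a long time without passing through it, and the curve $c_p$ then has bounded length along the path. In this section we show that this is the only obstruction to flaring, and we remove it by passing to a subsequence of the edges.

The first step is that if $\Phi$ is nearly constant, then most hooks persist, and the arcs between them stay short on average. An \emph{arc} here is a homotopy class of paths between punctures whose lifts join distinct cone points of $\widehat\Sigma_b$. Let $|\beta|_E$ be the flat length of the geodesic representative of $\beta$ in $\Sigma_E$. We write $m_E$ and $\Phi_E$ for the values of $m$ and $\Phi$ at the midpoint of $E$.

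\begin{lemma}\label{persist}
There are $\epsilon>0$ and $C_0$ with the following property. Let $E_1,\dots,E_n$ be an admissible path, and let $\alpha$ be a curve with $\Phi_{E_n}-\Phi_{E_1}<\epsilon\,m_{E_1}$. Then there are arcs $\beta_1,\dots,\beta_k$ such that, for each $1<i<n$, the geodesic of $\alpha$ in $\Sigma_{E_i}$ is the concatenation of their geodesics, and
$$\frac1k\sum_{j=1}^k|\beta_j|_{E_i}\le C_0.$$
\end{lemma}

\begin{proof}
By symmetry, assume that at least half of the hooks at the midpoint of $E_1$ are $\xi$-hooks. If $\epsilon$ is small, Proposition \ref{convexity} shows that $k\ge m_{E_1}/4$ of them persist, in the same order, up to the midpoint of $E_n$. They cut a period of the axis into arcs $\beta_1,\dots,\beta_k$. By (\ref{mPhi}), the number of hooks is $\lesssim m_{E_1}$ throughout. Proposition \ref{length} now gives
$$\sum_j|\beta_j|_{E_i}=|\alpha|_{E_i}\lesssim\ell_{E_i}(\alpha)\lesssim m_{E_1}\le4k.\qedhere$$
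\end{proof}

Say that an arc $\beta$ is \emph{short at $E$} if $|\beta|_E\le2C_0$ and its geodesic in $\Sigma_E$ has angles at most $2\pi$ at its interior vertices. Only finitely many arcs are short at a given edge. So there are finitely many $\Gamma$-orbits of pairs $(E,\beta)$ with $\beta$ short at $E$. Let $(E^1,\beta^1),\dots,(E^K,\beta^K)$ represent them.

A pseudo-Anosov class fixes no arc. By Theorem \ref{KL}, the stabilizer of $\beta^i$ in $\Gamma$ contains no loxodromics, and so fixes a cone point $p^i$. Define the \emph{star} $\St(p)$ of a cone point $p$ to consist of the edges incident to $p$ together with the edges $\gamma E^i$ for which $\gamma p^i=p$. Each star is a finite union of $\Gamma_p$-orbits. The stars have uniformly bounded diameter in $\GG$, and each edge lies in finitely many of them.

The edges at which a given arc $\beta$ is short form at most $K$ orbits of $\Stab(\beta)$, and each such orbit lies in one star. Thus
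\begin{equation}\label{stars}
\text{the edges at which $\beta$ is short are covered by $K$ stars.}
\end{equation}

Given an admissible path, consider the subsequences of its edges which contain the first and last edges and in which any two consecutive terms lie in a common star. The whole path is one. A shortest such subsequence $F_0,\dots,F_k$ is called a \emph{chain}. By minimality, two terms of a chain which lie in one star are consecutive.

\begin{proposition}\label{flare}
There is an integer $n_0$ such that, for every chain $F_0,\dots,F_k$, every $\lambda\in\ML$ and every $n_0\le j\le k-n_0$,
$$\ell_{F_j}(\lambda)\lesssim\Psi_{F_{j+n_0}}(\lambda)-\Psi_{F_{j-n_0}}(\lambda).$$
\end{proposition}

\begin{proof}
Set $n_0=4K+2$. By continuity and homogeneity, it suffices to treat a curve $\alpha$. Let $\delta$ be the increase of $\Phi$ from the midpoint of $F_{j-1}$ to the midpoint of $F_{j-1+n_0}$.

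Suppose that $\delta<\epsilon\,m_{F_{j-1}}$. One of the arcs given by Lemma \ref{persist} then has average length at most $C_0$ over the $n_0-1$ intermediate terms of the chain. It is short at half of them or more, hence at more than $2K$ terms. This contradicts (\ref{stars}), since a star contains at most two terms.

So $m_{F_{j-1}}\le\delta/\epsilon$. By (\ref{mPhi}), the number of hooks is $\lesssim\delta$ between the two midpoints, and Proposition \ref{length} gives $\ell_{F_j}(\alpha)\lesssim\delta$. Finally, $\delta\le\Psi_{F_{j+n_0}}(\alpha)-\Psi_{F_{j-2}}(\alpha)$ by the monotonicity of $\Phi$.
\end{proof}

\section{Bounded curves along a chain}\label{boundedsec}

We now show that if the two ends of a chain belong to the bounded curve set of a Kleinian surface group, then so does the whole chain. We write $\ell_\rho(\mu_E)$ for the sum of the lengths of the two curves of $\mu_E$.

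\begin{theorem}\label{bounded}
For every $M_0$ there is an $M$ such that, if $F_0,\dots,F_k$ is a chain and $\rho\in AH(\Sigma)$ satisfies $\ell_\rho(\mu_{F_0})\le M_0$ and $\ell_\rho(\mu_{F_k})\le M_0$, then $\ell_\rho(\mu_{F_j})\le M$ for all $j$.
\end{theorem}

The idea is to rescale at a term where the length is largest. In the limit we obtain a lamination whose length is bounded along a limiting chain. In each direction this chain either is infinite or ends at a cusp. Proposition \ref{flare} controls the lamination in the first case, and Lemma \ref{disjoint} in the second.

\begin{proof}
Suppose not. Then there are chains $(F^n_j)$ and representations $\rho_n$ satisfying the hypothesis, with
$$M_n=\max_j\ell_{\rho_n}(\mu_{F^n_j})\to\infty.$$
Reindex each chain so that the maximum occurs at $j=0$. We pass to subsequences freely. After applying elements of $\Gamma$, we may assume that $F_0^n=F_0$ is a fixed directed edge.

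Theorem \ref{thurston} provides $\lambda_n\in\ML$ and $C$ such that
\begin{equation}\label{approx}
|\ell_{\rho_n}(\alpha)-i(\lambda_n,\alpha)|\le C\ell_{F_0}(\alpha)
\end{equation}
for all curves $\alpha$. By (\ref{fill}), we may assume that $\lambda_n/M_n$ converges to some $\lambda_\infty\ne0$. If $F^n_j=F_j$ does not depend on $n$, then
$$i(\lambda_\infty,\mu_{F_j})=\lim\ell_{\rho_n}(\mu_{F_j})/M_n\le1.$$
Such a term is not an end of the chains, since the limit would then be $0$ and $\mu_{F_j}$ fills. Let $\lambda$ be a minimal component of $\lambda_\infty$. The lengths $\ell_{F_j}(\lambda)$ are uniformly bounded over all such terms.

By a diagonal argument, we may assume that one of the following two cases occurs in the forward direction.

\smallskip
{\bf Infinite case:} for each $j\ge0$, the directed edge $F^n_j$ is eventually constant, equal to $F_j$. By (\ref{upper}), the nondecreasing sequence $\Psi_{F_j}(\lambda)$ is bounded, and so converges. Proposition \ref{flare} gives $\ell_{F_j}(\lambda)\to0$, and hence $\Psi_{F_j}(\lambda)\to0$. Thus $\Psi_{F_0}(\lambda)\le0$. Equality would make all later terms of the sequence vanish, and Proposition \ref{flare} would give $\ell_{F_{n_0}}(\lambda)=0$. So
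\begin{equation}\label{infinite}
\Psi_{F_0}(\lambda)<0\qquad\text{and}\qquad\ell_{F_j}(\lambda)\to0.
\end{equation}

\smallskip
{\bf Cusp case:} for some $j\ge0$, the terms $F_0,\dots,F_j$ are constant and the edges $F^n_{j+1}$ are distinct. We may assume that $F_j$ and $F^n_{j+1}$ lie in a fixed star $\St(p)$, and that $F^n_{j+1}=g_nF'$, where $F'$ is fixed and the $g_n=r^{a_n}l^{k_n}\in\Gamma_p$ are distinct. We claim that
\begin{equation}\label{cuspcase}
i(\lambda,c_p)=0,\qquad\text{and if $\lambda$ is outer then }\Psi_{F_0}(\lambda)\le0.
\end{equation}

Choose $c\in\mu_{F'}$ with $i(c,c_p)>0$, and let $\nu$ be the projective limit of $\alpha_n=\Delta(g_n)c$ given by Lemma \ref{cusp}. Since $\ell_{\rho_n}(\alpha_n)\le M_n$, the estimate (\ref{approx}) gives
$$i\Big(\frac{\lambda_n}{M_n},\frac{\alpha_n}{\ell_{F_0}(\alpha_n)}\Big)\le\frac1{\ell_{F_0}(\alpha_n)}+\frac C{M_n}\longrightarrow0.$$
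So $i(\lambda,\nu)=0$. As $\nu$ contains $c_p$ or a lamination filling $W_p$, we get $i(\lambda,c_p)=0$.

Suppose that $|a_n|\to\infty$. For large $n$, the midpoints of $F_j$ and $F^n_{j+1}$ lie in non-adjacent $\xi$-sectors at $p$. By Lemma \ref{paths}, the admissible path between them passes through $p$. Lemma \ref{disjoint}, applied to the reversed path, gives $\Psi_{F_0}(\lambda)\le0$.

Suppose instead that $a_n$ is bounded and $\lambda$ is outer. Then $\lambda$ is a multiple of $\nu$, and
$$\Psi_{F_0}(\lambda)\le\Psi_{F^n_{j+1}}(\lambda)\lesssim\ell_{F^n_{j+1}}(\lambda)=\ell_{F'}(\Delta(g_n)^{-1}\lambda)\longrightarrow0.$$
This proves (\ref{cuspcase}).

\smallskip
The same two cases occur in the backward direction, with the inequalities for $\Psi_{F_0}$ reversed. We now compare the two directions.

If both are infinite, then (\ref{infinite}) gives both $\Psi_{F_0}(\lambda)<0$ and $\Psi_{F_0}(\lambda)>0$.

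If both end at cusps, these cusps are distinct, because no star contains two non-consecutive terms of a chain. Then $\lambda$ is disjoint from two cusp curves, contrary to Lemma \ref{disjoint}.

In the remaining case we may assume that the backward direction is infinite and that the forward direction ends at $p$. Then $\Psi_{F_0}(\lambda)>0$, so $\lambda$ is inner at $p$ by (\ref{cuspcase}). Any finite set of the edges $F_j$, $j\le0$, lies on one admissible path. By Lemma \ref{paths}, their endpoints other than $p$ lie in at most two $\xi$-sectors and two $\eta$-sectors at $p$. Let $a>0$ be the least of the initial derivatives of $h_\lambda$ and $v_\lambda$ in these sectors, given by Lemma \ref{disjoint}.

Let $q\ne p$ be an endpoint of $F_j$, and join $p$ to $q$ by an admissible path. This path starts in the sectors containing $q$, and the product of its $\xi$-variation and its $\eta$-variation is at least $1$. By convexity and (\ref{upper}),
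$$a^2\le h_\lambda(q)\,v_\lambda(q)\lesssim\ell_{F_j}(\lambda)^2.$$
This contradicts the fact that $\ell_{F_j}(\lambda)\to0$ as $j\to-\infty$.
\end{proof}

\section{Ordering and the proofs of the main theorems}\label{ordering}

Given a chain $F_0,\dots,F_k$, let $\rho$ be the quasifuchsian representation with end invariants $\nu^-=X_{F_0}$ and $\nu^+=X_{F_k}$. Bers' inequality \cite{Bers} says that $\ell_\rho\le2\ell_{F_0}$ and $\ell_\rho\le2\ell_{F_k}$. By Theorem \ref{bounded}, there is a universal constant $M$ such that
\begin{equation}\label{allbounded}
\ell_\rho(\mu_{F_j})\le M\qquad(0\le j\le k).
\end{equation}
We use this representation in both proofs below.

\subsection{Progress in the curve complex}

\restate{Theorem}{main}{The map $p\mapsto c_p$ is a $\Gamma$-equivariant quasi-isometric embedding of $\GG$ in $\CC(\Sigma)$.}

Each term of a chain gives a surface of bounded geometry which separates the two ends of $N_\rho$. A path in the curve complex gives a route between the ends, whose size in the thick part is at most proportional to the length of the path. We compare the two by counting, using the bounded diameter lemma as in \cite[\S2.7]{BBCM}.

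\begin{proof}
The map is equivariant, and it is Lipschitz because there are finitely many orbits of edges. Let $p\ne q$, and let $F_0,\dots,F_k$ be a chain for an admissible path from $p$ to $q$. Since stars have bounded diameter, $d_\GG(p,q)\lesssim k+1$. Let $c_p=\gamma_0,\dots,\gamma_d=c_q$ be a geodesic in $\CC(\Sigma)$, where $d\geq1$ by Lemma \ref{disjoint}. It suffices to show that $k+1\lesssim d$.

We first construct a path-connected set $A\subset N_\rho$ meeting both boundary components of the convex core. For $1\le i\le d$, choose a pleated surface realizing $\gamma_{i-1}\cup\gamma_i$, and include in $A$ the image of the complement of its standard cusp neighborhoods. By Sullivan's theorem (see \cite{EM}), $c_p$ has a representative of uniformly bounded length on the lower boundary of the convex core. Join a point of it to $c_p^*$ by the geodesic arc which, in the cover associated to $c_p$, is perpendicular to the axis. Include this arc in $A$, together with the corresponding arc for $c_q$ and the upper boundary.

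A non-peripheral loop of uniformly bounded length passes through every point of $A$. So there is a universal $\delta>0$ such that $A$ misses the $\delta$-thin cusp neighborhoods of $N_\rho$. Moreover, for each $\epsilon>0$, the intersection of $A$ with the $\epsilon$-thick part of $N_\rho$ is covered by $C(\epsilon)d$ unit balls. For the pleated surfaces this holds because thin parts map into thin parts, and the thick part of a surface of fixed area is covered by boundedly many unit balls. For the two arcs it holds because the loop representing $c_p$ or $c_q$ shrinks exponentially along the arc until it is within distance $1$ of its geodesic.

Now consider the pleated surface $f_j:Y_j=Y_{F_j}(\rho)\to N_\rho$. By (\ref{allbounded}) and Theorem \ref{thurston}, the filling pair $\mu_{F_j}$ has uniformly bounded length on $Y_j$. Hence the complement in $Y_j$ of the $\delta$-thin cusp neighborhoods has uniformly bounded diameter.

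The map $f_j$ has image in the convex core and is properly homotopic to a level surface. It therefore has intersection number $\pm1$ with a proper line running from the lower end of $N_\rho$ to the upper end. So its image meets $A$, at a point $z_j$. Since $z_j$ is not in a $\delta$-thin cusp neighborhood, both curves of $\mu_{F_j}$ are represented by loops of uniformly bounded length based at $z_j$. These loops do not commute. By the Margulis lemma, $z_j$ lies in the $\epsilon$-thick part for a universal $\epsilon$.

The points $z_0,\dots,z_k$ are thus covered by $\lesssim d$ unit balls. At a point of the $\epsilon$-thick part, the number of homotopy classes of loops of a given bounded length is uniformly bounded. Hence only boundedly many curves occur in the pairs $\mu_{F_j}$ for which $z_j$ lies in one ball. By Lemma \ref{disjoint}, distinct edges give distinct pairs. So each ball contains boundedly many of the $z_j$, and $k+1\lesssim d$.
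\end{proof}

\begin{proof}[Proof of Corollary \ref{cc}]
By the tameness theorem \cite{Agol,CG} and the covering theorem \cite{Canary}, $G$ is either geometrically finite or a virtual fiber group. Virtual fiber groups of $\Gamma$ contain parabolics, so $G$ is a convex cocompact Kleinian group. It is therefore relatively quasiconvex in $\Gamma$ \cite{Hruska}, and it meets every cusp subgroup trivially. By \cite[Theorem 4.19]{Osin}, its orbit map to $\GG$ is a quasi-isometric embedding. Theorem \ref{main} and \cite{KL08,Ham} now show that $\Delta(G)$ is convex cocompact.

Since the cover $S\to T$ is ramified at every preimage of a puncture, quadratic differentials on $\Sigma$ with at most simple poles pull back to holomorphic ones on $S$. The induced map of Teichm\"uller spaces is therefore an isometric embedding. A convex cocompact group is by definition one with quasiconvex orbits in Teichm\"uller space, so the lifts are convex cocompact. The associated extensions are hyperbolic by \cite{Ham}.
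\end{proof}

\subsection{Subsurface projections}

\restate{Theorem}{proj}{There is a constant $C$ such that $d_W(\mu_E,\mu_{E'})\le C$ for all edges $E,E'$ and every essential subsurface $W\subsetneq\Sigma$ which is not an annulus, a pair of pants, or one of the tori $W_p$.}

The ordering theorem places each term of a chain near one of the two end invariants in $\CC(W)$. A large projection would then have to be crossed in a single step.

\begin{proof}
We first bound $d_W(\mu_F,\mu_{F'})$ when $F$ and $F'$ lie in one star $\St(p)$. The star is a finite union of $\Gamma_p$-orbits, and $\Gamma_p$ fixes $c_p$ and $c_p'$. So both pairs have uniformly bounded intersection number with these two curves. If either curve has nonempty projection to $W$, then both pairs project uniformly close to it. The only essential subsurface missed by both $c_p$ and $c_p'$, other than annuli and pairs of pants, is $W_p$. Hence there is a universal $C_1$ with $d_W(\mu_F,\mu_{F'})\le C_1$.

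Join an endpoint of $E$ to a different endpoint of $E'$ by an admissible path, and let $F_0,\dots,F_k$ be a chain for it. By the previous paragraph, it suffices to bound $d_W(\mu_{F_0},\mu_{F_k})$. With $\rho$ as above, this distance differs from $d_W(\nu^-,\nu^+)$ by a uniformly bounded amount.

Each pair $\mu_{F_j}$ fills, so it contains a curve $\alpha_j$ crossing $\partial W$. By (\ref{allbounded}) and Theorem \ref{BBCM}, the projection of $\alpha_j$ to $\CC(W)$ lies within $c$ of that of $\nu^-$ or of $\nu^+$. The projection of $\alpha_0$ is uniformly close to that of $\nu^-$, the projection of $\alpha_k$ is uniformly close to that of $\nu^+$, and consecutive projections are uniformly close to each other. It follows that $d_W(\nu^-,\nu^+)$ is uniformly bounded.
\end{proof}

\end{document}
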